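\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{ThmABC}{Theorem}
\renewcommand{\theThmABC}{\Alph{ThmABC}}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\CCC}{\mathcal C}
\newcommand{\EEE}{\mathcal E}
\newcommand{\FFF}{\mathcal F}
\newcommand{\GGG}{\mathcal G}
\newcommand{\HHH}{\mathcal H}
\newcommand{\LLL}{\mathcal L}
\newcommand{\NNN}{\mathcal N}
\newcommand{\OOO}{\mathcal O}
\newcommand{\Fg}{\mathfrak g}
\newcommand{\Fh}{\mathfrak h}
\newcommand{\Fk}{\mathfrak k}
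\newcommand{\Fm}{\mathfrak m}
\newcommand{\sW}{{}^sW}
\newcommand{\sBT}{{}^s\mathrm{BT}}
\newcommand{\sGr}{{}^s\mathrm{Gr}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\BdR}{B_{\mathrm{dR}}^+}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\BT}{BT}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Disp}{Disp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}

\begin{document}

\title{The parahoric BT stack is smooth over the local model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every parahoric group scheme and every minuscule cocharacter at an odd prime, we construct a tower of formal algebraic stacks of Barsotti--Tate type that is smooth over the local model. Its special fiber is a gerbe over a stack of truncated displays. This gives an answer to a question of Gardner--Madapusi.
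\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main result}

Let $G$ be a connected reductive group over $\QQ_p$ with a parahoric model $\GGG$, and let $\mu$ be a conjugacy class of minuscule cocharacters. We write $E$ for the reflex field, $\OOO$ for its ring of integers, and $k$ for its residue field.

When $\GGG$ is reductive, the work of Drinfeld and Gardner--Madapusi \cite{GM} provides smooth formal algebraic stacks $\BT_n^{\GGG,\mu}$, which for $\GL_h$ classify truncated Barsotti--Tate groups. By a theorem of Lau \cite{La2}, their special fibers are gerbes over stacks of truncated displays. For general $\GGG$ the definition breaks down because $\mu$ need not extend to $\GGG$. Moreover the desired stacks cannot be smooth: they should have the singularities of the local model $M=M_{\GGG,\mu}$ of \cite{SW,AGLR}. To find them is posed as a problem in \cite[\S1.2]{GM}.

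Several approximations are available. Over perfect rings there are Witt vector shtukas and their truncations; see \cite{XZ}. For data of Hodge type, Kisin--Pappas and Kisin--Pappas--Zhou \cite{KP,KPZ} work with Dieudonn\'e displays over complete local rings. Pappas \cite{Pa} defines parahoric Witt vector displays over normal flat rings, and Hoff \cite{Ho} extends them to stacks with truncations in the Hodge type setting. However, already for $\GL_h$, Witt vector displays recover $p$-divisible groups only under a nilpotence condition.

We construct the missing stacks for odd $p$, with no restriction on the type or the ramification of $G$.

\begin{ThmABC}
\label{Th:Main}
Let $p$ be odd. There is a tower of $p$-adic formal algebraic stacks $\sBT_n^{\GGG,\mu}$, $n\ge1$, of finite type over $\OOO$ and with affine diagonal, together with compatible morphisms
\[
\sBT_n^{\GGG,\mu}\to[\GGG\backslash M]
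\]
that are smooth and surjective of relative dimension zero. The transition morphisms are smooth and surjective. The limit $\sBT_\infty^{\GGG,\mu}$ has the following properties.
\begin{enumerate}
\item Its points over a perfect $k$-algebra are the Witt vector $\GGG$-shtukas bounded by $\mu$.
\item Its points over $\OOO_C$, for a complete algebraically closed extension $C$ of $E$, are the Breuil--Kisin--Fargues modules with $\GGG$-structure of type $\mu$.
\item The deformation functor of a $\bar k$-point is pro-represented by the complete local ring of $M\otimes\breve\OOO$ at a corresponding point.
\end{enumerate}
\end{ThmABC}

Lau's theorem has the following parahoric counterpart.

\begin{ThmABC}
\label{Th:Gerbe}
The special fiber of $\sBT_n^{\GGG,\mu}$ is a gerbe over an algebraic stack $\Disp_n^{\GGG,\mu}\otimes k$ of truncated parahoric displays. It is banded by a commutative $n$-smooth group scheme of dimension $\dim G$.
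\end{ThmABC}

The band is given by an explicit formula; see Proposition \ref{Pr:gerbe}.

\subsection{Reduction to a statement on local models}

In place of the syntomification we use the sheaf $\sW$ of sheared Witt vectors \cite{BMV,Dr2,HL}, following Drinfeld's proposal for the reductive case. A point $y\in M(\OOO_C)$ determines a coset $g\,\GGG(\Ainf)$ in $G(\Ainf[1/p\xi])$. Its Frobenius twist gives a $\GGG$-torsor over $\sW(\OOO_C)$ that is trivialized after inverting $p$. The main point is that these torsors vary algebraically, also across the singularities of $M$.

\begin{ThmABC}
\label{Th:Sheared}
There is a unique $\GGG(\sW)$-torsor on the $p$-adic completion of $M$, trivialized after inverting $p$, whose fiber at every $y\in M(\OOO_C)$ is the one just described.
\end{ThmABC}

The precise formulation is Proposition \ref{Pr:gamma}. The total space $\EEE$ of this torsor carries a second action of $\GGG(\sW)$. The stack $\sBT_\infty^{\GGG,\mu}$ is the quotient of $\EEE$ by conjugation, and $\sBT_n^{\GGG,\mu}$ is obtained by reducing torsors modulo $p^nV\sW$ and their Frobenius structure modulo $p^n$.

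\subsection{The reductive case}

If $\GGG$ is reductive, $\sBT_\infty^{\GGG,\mu}$ is the stack of sheared $(\GGG,\mu)$-displays; see Remark \ref{Re:reductive}. For $\GL_h$ this is the stack of $p$-divisible groups by Hoff--Lau \cite{HL}. For other reductive groups, the comparison of sheared displays with the stacks of \cite{GM} is the subject of \cite[Conjecture D.8.4]{Dr1}, which we neither use nor address.

Our truncations differ from those of \cite{GM} in one respect. We keep the Hodge filtration over the base ring instead of reducing it modulo $p^n$, since we want a morphism to $[\GGG\backslash M]$. Accordingly our stacks have the dimension of $[\GGG\backslash M]$. We do not treat $p=2$, and we do not prove a Grothendieck--Messing theorem for general divided power thickenings.

\subsection{On the proof of Theorem \ref{Th:Sheared}}

The sheaf $\sW$ is a fiber product $W\times_QQ^{\perf}$. Lattices over $Q^{\perf}$ can be read off from the perfection of the special fiber. Thus, once the lattice over $W$ has been found, the remaining problem concerns only sections of $Q$, and these are controlled by Picard groups of affine lines.

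For Weil restrictions of split groups we write down the torsor on a splitting model, in the sense of \cite{PR}, and contract it to $M$ along a tower of $\PP^1$-contractions. This is a non-perfect version of the descent used by Bhatt--Scholze \cite{BS}. A general parahoric is reached through a central modification and a closed embedding, as in \cite{KP,KPZ}.

\subsection{Outline}

After recollections in \S\ref{Se:sW}, we attach stacks to an abstract modification datum in \S\ref{Se:data} and prove their algebraicity in \S\ref{Se:alg}. Sheared lattices are studied in \S\S\ref{Se:Gr}--\ref{Se:descent}. Theorem \ref{Th:Sheared} is proved in \S\ref{Se:local-model}, and Theorems \ref{Th:Main} and \ref{Th:Gerbe} in \S\ref{Se:conclusions}. Throughout, $p$ is odd.

\section{Sheared Witt vectors}
\label{Se:sW}

\subsection{Topology}

Sheaves and stacks on $p$-nilpotent rings refer to the countably syntomic topology of \cite[\S2]{HL}. Its coverings are given by faithfully flat homomorphisms that are colimits of sequences of syntomic homomorphisms. If $N\subseteq R$ is a nilpotent ideal, every covering of $R/N$ is refined by the reduction of a covering of $R$. Coverings are stable under composition and, by a diagonal argument, under countable composition.

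\subsection{Recollections}

Let $\hat W(R)\subseteq W(R)$ be the nil ideal of Witt vectors whose entries are nilpotent and almost all zero. Put $Q=W/\hat W$ and
\[
\sW=W\times_QQ^{\perf},
\]
where the superscript denotes the limit along $F$. This is a derived $p$-complete fpqc sheaf of rings with operators $F$ and $V$. They satisfy $FV=p$ and $V(x)y=V(xF(y))$, and $VF=p$ in characteristic $p$. We write $R_{\perf}$ for the colimit perfection of $R/p$. The following facts are taken from \cite[\S2]{HL}; see also \cite{BMV,Dr2}.

\begin{enumerate}
\item[(W1)] There are exact sequences of sheaves
\begin{gather*}
0\to\hat W\to\sW\to Q^{\perf}\to0,\qquad
0\to\lim\nolimits_n\hat W[F^n]\to W^{\perf}\to\sW\to0,\\
0\to\hat W[F^n]\to\sW\xrightarrow{F^n}\sW\to0,\\
0\to\sW\xrightarrow{V^n}\sW\to W_n\to0,\qquad
0\to Q^{\perf}\xrightarrow{p^n}Q^{\perf}\to W_n((-)_{\perf})\to0.
\end{gather*}
The last two are exact on $R$-points if $R_{\red}$ is perfect. For perfect $R$ we have $\sW(R)=W(R)$.
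\item[(W2)] For a nilpotent ideal $N\subseteq R$ we have $Q^{\perf}(R)=Q^{\perf}(R/N)$. The homomorphism $\sW(R)\to\sW(R/N)$ has kernel $\hat W(N)$. It is surjective locally on $R$, and surjective if $R_{\red}$ is seminormal.
\item[(W3)] Via the Artin--Hasse exponential, $\hat W$ is a direct summand of the sheaf $R\mapsto\ker(R[T]^\times\to R^\times)$. If $R_{\red}$ is seminormal, then $H^1(R,\hat W)=0$ and hence $Q(R)=W(R)/\hat W(R)$.
\end{enumerate}

Since $\sW(R)$ is derived $p$-complete and $V(x)^2=pV(x^2)$, the ideal generated by $p$ and $V\sW(R)$ is Henselian.

\begin{Lemma}
\label{Le:surj}
Each of the homomorphisms $\sW\to W_n$, $F:\sW\to\sW$, $W^{\perf}\to\sW$, and $\sW\to\sW(-/N)$ induces a surjection of sheaves on the points of any smooth affine scheme.
\end{Lemma}

\begin{proof}
The homomorphisms are surjective, and their kernels are Henselian ideals.
\end{proof}

The next lemma is Zink's argument from \cite[Theorem 81]{Zi}.

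\begin{Lemma}
\label{Le:Zink}
Let $\phi$ be an $r\times r$ matrix over $W(R)$ and $N\subseteq R$ a nil ideal. The map
\[
N^r\times\hat W(N)^r\to\hat W(N)^r,\qquad(x,y)\mapsto[x]+Vy-\phi y
\]
is bijective.
\end{Lemma}

\begin{proof}
By passing to colimits it suffices to treat non-unital nilpotent $R$-algebras $N$. If $N^2=0$, then $\hat W(N)=\bigoplus_{i\ge0}V^i[N]$. The matrix $\phi$ preserves the degree $i$ and $V$ raises it by one, so the assertion is clear. In general let $I$ be the last non-zero power of $N$. Since $NI=0$, the map for $N$ is equivariant with respect to the map for $I$, with quotient the map for $N/I$. We conclude by induction.
\end{proof}

\section{Modification data and their stacks}
\label{Se:data}

In this section and the next, $\GGG$ can be any smooth affine group scheme over $\ZZ_p$, and $M$ any separated $\OOO$-scheme of finite type with an action of $\GGG$. Let $\Fg=\Lie\GGG$, of rank $r$.

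\subsection{Congruence groups}

For a non-unital algebra $J$ let $\GGG(J)$ be the kernel of $\GGG(\ZZ_p\oplus J)\to\GGG(\ZZ_p)$. If $J^2=0$, this is $\Fg\otimes J$. For an element $a$ of a ring $A$, let $A_{(a)}$ be $A$ with the product $(x,y)\mapsto axy$. The functor $A\mapsto\GGG(A_{(a)})$ is a smooth affine group scheme $\GGG_{(a)}$, the deformation to the normal cone of the unit section. If $a$ is not a zero divisor, then $\GGG_{(a)}(A)=\GGG(aA)$. We put
\[
\GGG_n=\GGG_{(p^n)},\qquad K_n=\GGG_n(\sW),\qquad K=K_0.
\]

Multiplication by $p^{n-m}$ gives homomorphisms $\iota:K_n\to K_m$ for $n\ge m$. The group $K$ acts on $K_n$ by conjugation, written $a\mapsto{}^ha$, and ${}^{\iota(a)}a'=aa'a^{-1}$. Since $V(x)V(y)=V(pxy)$, the Verschiebung gives an injective homomorphism $V:K_{n+1}\to K_n$ with image $\GGG_n(V\sW)$. It commutes with $\iota$ and satisfies $FV=\iota$ and ${}^hV(c)=V({}^{Fh}c)$.

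\subsection{Modification data}

\begin{Defn}
A \emph{modification datum} consists of a right $K$-torsor $\EEE\to M$ over $p$-nilpotent rings, a commuting left action of $K$ on $\EEE$ that lifts the action on $M$ through $K\to\GGG$, and, for each $e\in\EEE(R)$, a homomorphism $\Phi_e:\GGG_1\to\GGG$ of group schemes over $\sW(R)$. We require that $\Phi_e$ is compatible with base change and that
\begin{align}
\label{Eq:M1}
\Phi_{heh'}&=\Ad(h')^{-1}\circ\Phi_e\circ\Ad(Fh)^{-1}&&\text{for }h,h'\in K,\\
\label{Eq:M2}
V(c)\,e&=e\,\Phi_e(c)&&\text{for }c\in K_1.
\end{align}
\end{Defn}

One should think of $e$ as an element of $G(\sW[1/p])$, with $heh'=F(h)\cdot e\cdot h'$ and $\Phi_e=\Ad(e)^{-1}$.

We fix a modification datum. Each $\Phi_e$ induces $\Phi_e:K_{n+1}\to K_n$. For an ideal $J\subseteq\sW(R)$ killed by $p^n$, the groups $\GGG_{n+1}(J)$ and $\GGG_n(J)$ are both $\Fg\otimes J$, and $\Phi_e$ acts by the linear map
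\[
\phi_e=\Lie\Phi_e\in\End(\Fg)\otimes\sW(R).
\]

\subsection{Definition of the stacks}

The group $H_n=K_n\rtimes K$ acts on $\EEE$ by
\[
(a,h)*e=h\,e\,h^{-1}\iota(a)^{-1}.
\]
For $e\in\EEE$ and $c\in K_{n+1}$ let $\nu_e(c)=(\Phi_e(c)V(c)^{-1},\,\iota V(c))\in H_n$.

\begin{Lemma}
\label{Le:nu}
The map $\nu_e$ is an injective homomorphism into the stabilizer of $e$. For $\gamma\in H_n$, conjugation by $\gamma$ carries the image of $\nu_e$ to the image of $\nu_{\gamma*e}$.
\end{Lemma}

\begin{proof}
The relation ${}^{\iota V(c)}a=V(c)aV(c)^{-1}$ shows that $\nu_e$ is a homomorphism, and \eqref{Eq:M2} gives $\nu_e(c)*e=e$. By \eqref{Eq:M1}, conjugation by $(a,1)$ sends $\nu_e(c)$ to $\nu_{(a,1)*e}(c)$, and conjugation by $(1,h)$ sends it to $\nu_{(1,h)*e}({}^{Fh}c)$.

Suppose $\nu_e(c)=1$. Then $c$ has trivial image in $K_1$, so $c\in\Fg\otimes\sW[p^n]$. As $Q^{\perf}$ is torsion-free, $c\in\Fg\otimes\hat W$. Now $\phi_ec=Vc$, and $c=0$ by Lemma \ref{Le:Zink}.
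\end{proof}

\begin{Defn}
The stack $\sBT_n$ is associated to the groupoid with objects $\EEE$ in which the morphisms $e\to e'$ form the quotient
\[
\{\gamma\in H_n\mid\gamma*e=e'\}/\nu_e(K_{n+1}).
\]
The stack $\sBT_\infty$ is the quotient of $\EEE$ by the action $h*e=heh^{-1}$ of $K$.
\end{Defn}

The homomorphisms $K\to H_{n+1}\to H_n\to\GGG$, given by $h\mapsto(1,h)$, by $\iota$, and by reduction of $h$, induce morphisms
\[
\sBT_\infty\to\sBT_{n+1}\to\sBT_n\to[\GGG\backslash M].
\]

The quotient $\EEE_n=\EEE/\GGG(V^n\sW)$ is a torsor over $M$ under the smooth affine group scheme $\GGG(W_n)$. By \eqref{Eq:M2}, the left action of $K$ on $\EEE_n$ factors through $\GGG(W_{n+1})$. The stack of \emph{truncated displays} is the quotient by conjugation
\[
\Disp_n=[\EEE_n/\GGG(W_{n+1})].
\]
It is a formal algebraic stack of finite type with affine diagonal, and it is smooth and surjective of relative dimension zero over $[\GGG\backslash M]$.

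\section{Algebraicity}
\label{Se:alg}

\subsection{The special fiber}

In characteristic $p$, the map $\iota:K_n\to K$ equals $V^nF^n$, and $\iota V:K_{n+1}\to K$ equals $V^{n+1}F^n$. By Lemma \ref{Le:surj}, their images are $\GGG(V^n\sW)$ and $\GGG(V^{n+1}\sW)$. Both kernels are $\Fg\otimes\hat W[F^n]$, because $\hat W[F^n]$ is killed by $p^n$. In particular there is a morphism
\begin{equation}
\label{Eq:to-Disp}
\sBT_n\otimes k\to\Disp_n\otimes k.
\end{equation}

\begin{Prop}
\label{Pr:gerbe}
The morphism \eqref{Eq:to-Disp} is a gerbe. Its inertia at $e$ is
\[
D_e=\operatorname{coker}\bigl(\phi_e-V:\Fg\otimes\hat W[F^n]\to\Fg\otimes\hat W[F^n]\bigr),
\]
a commutative $n$-smooth group scheme of dimension $r$. The morphism is algebraic and smooth of relative dimension zero, with finite diagonal.
\end{Prop}

\begin{proof}
The morphism is locally surjective on objects. If $h\in K$ gives an isomorphism between the images of $e$ and $e'$, then $heh^{-1}=e'h'$ with $h'\in\GGG(V^n\sW)$. Locally $h'=\iota(a)$, and $(a,h)*e=e'$. So the morphism is a gerbe.

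An element of the inertia is represented by $(a,h)$ with $h\in\GGG(V^{n+1}\sW)$. After multiplication by some $\nu_e(c)$ we have $h=1$, and then $\iota(a)=1$. The remaining freedom is $c\in\ker(\iota V)$. This gives the formula for $D_e$. Since $\hat W[F^n](R)=\hat W(R[F^n])$, Lemma \ref{Le:Zink} identifies $D_e$ with $\alpha_{p^n}^r$ as a pointed scheme. This is the meaning of $n$-smooth \cite{Dr1}. Being commutative, the inertia descends to a group scheme $D$ over $\Disp_n\otimes k$.

Over an affine scheme $\Spec R\to\Disp_n\otimes k$, the gerbe has a section over a covering $R'=\operatorname{colim}R_i$ with $R_i$ syntomic over $R$. The gerbe is then described by a $D$-torsor over $R'\otimes_RR'$ with a composition law. These data are of finite presentation and hence defined over some $R_i$, so the gerbe becomes isomorphic to $BD$ over $R_i$. This proves the last assertion.
\end{proof}

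\subsection{Lifting algebraicity}

We pass to mixed characteristic by a Rim--Schlessinger condition, as is done in \cite{HL} for a related purpose. A stack $\FFF$ satisfies (RS) if
\[
\FFF(A_1\times_{A_0}A_2)\cong\FFF(A_1)\times_{\FFF(A_0)}\FFF(A_2)
\]
whenever $A_1\to A_0\leftarrow A_2$ are surjective with nilpotent kernels.

\begin{Lemma}
\label{Le:lift}
Let $J\subseteq R$ be a nilpotent ideal and $\FFF$ a stack over $R$ satisfying \textup{(RS)}. Assume that objects of $\FFF$ lift locally along nilpotent thickenings, and that $\FFF_0=\FFF\otimes R/J$ is a smooth quasi-compact algebraic stack with affine diagonal. Then $\FFF$ is a smooth quasi-compact algebraic stack over $R$ with affine diagonal.
\end{Lemma}

\begin{proof}
Let $N\subseteq A$ be an ideal with $N^2=JN=0$, put $A_0=A/(N+JA)$, and let $x\in\FFF(A/N)$. We have $A\times_{A/N}A\cong A\times_{A_0}(A_0\oplus N)$. By (RS), the lifts of $x$ therefore form a torsor under the Picard stack $T_x\otimes N$, where $T_x$ is the tangent complex of $\FFF_0$ at the image of $x$. This complex lies in degrees $-1$ and $0$, and $A$ is affine, so the torsor is trivial. Hence $\FFF$ is formally smooth.

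Choose a smooth surjection $U_0\to\FFF_0$ with $U_0$ affine. Lift $U_0$ to a smooth affine $R$-scheme $U$, and lift the morphism to $U\to\FFF$. The torsor structure shows that $U\to\FFF$ is formally smooth, and so it is surjective locally in the \'etale topology.

The sheaf $Z=U\times_\FFF U$ satisfies (RS), is formally smooth over $U$, and reduces to a smooth affine scheme $Z_0$ over $R/J$. Lift $Z_0$ to a smooth affine $R$-scheme $Z'$ with a morphism $Z'\to Z$. This morphism is bijective on $A/J^iA$-points by induction on $i$, again by the torsor structure. Thus $\FFF$ is presented by a smooth groupoid of affine schemes.
\end{proof}

\begin{Prop}
\label{Pr:alg}
The stack $\sBT_n$ is a $p$-adic formal algebraic stack of finite type with affine diagonal. It is smooth and surjective of relative dimension zero over $[\GGG\backslash M]$, and $\sBT_{n+1}\to\sBT_n$ is smooth and surjective.
\end{Prop}

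\begin{proof}
Let $\Spec R\to M$ be given with $p$ nilpotent in $R$, and let $\FFF_n$ be the fiber of $\sBT_n$ over $\Spec R\to[\GGG\backslash M]$. It is defined like $\sBT_n$, with $\EEE_R$ and $K_n\rtimes V(K_1)$ in place of $\EEE$ and $H_n$. Objects and morphisms lift locally along nilpotent thickenings by Lemma \ref{Le:surj}.

To verify (RS), let $A=A_1\times_{A_0}A_2$ and work with flat $A$-algebras $B$. Put $B_i=B\otimes_AA_i$. Since coverings of $B_i$ lift to $B$ up to refinement, the substitution $B\mapsto B_i$ commutes with stackification. By (W2), the sheaves $K_j$ and $\EEE_R$ take the square formed by $B$ and the $B_i$ to a Cartesian square of surjections. The same follows for the sheaf of morphisms, because it is a quotient by the free action of $K_{n+1}$ from Lemma \ref{Le:nu}. We obtain a strictly Cartesian square of sheaves of groupoids in which morphisms lift locally. Such a square is $2$-Cartesian after stackification.

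Now Lemma \ref{Le:lift} and Proposition \ref{Pr:gerbe} give all assertions on $\sBT_n$. The transition morphism is surjective on objects. The local lifting of morphisms shows that $\FFF_{n+1}\to\FFF_n$ is surjective on $H^0$ of tangent complexes, so it is smooth.
\end{proof}

\subsection{The limit}

\begin{Prop}
\label{Pr:limit}
We have $\sBT_\infty\cong\lim_n\sBT_n$.
\end{Prop}

\begin{proof}
The ring $A=\sW(R)$ is derived $p$-complete, so $\GGG(A)=\lim\GGG(A/^Lp^n)$. The groupoid $[\GGG(A)/\GGG_n(A)]$ is the essential image of $\GGG(A)$ in $\GGG(A/^Lp^n)$. Hence $\GGG(A)=\lim\,[\GGG(A)/\GGG_n(A)]$. Concretely, each sequence $a_n\in K_n(R)$ can be written uniquely as $b_n\,\iota(b_{n+1})^{-1}$, and also uniquely as $\iota(b_{n+1})^{-1}b_n$, with $b_n\in K_n(R)$.

Over a covering, an object of the limit is given by elements $e_n\in\EEE$ and morphisms $(a_n,h_n):e_{n+1}\to e_n$ in $\sBT_n$. We can arrange successively that $h_n=1$. If $a_n=b_n\iota(b_{n+1})^{-1}$, then $e=e_n\iota(b_n)$ is independent of $n$, and the morphisms $(b_n,1):e\to e_n$ are compatible. This proves local essential surjectivity.

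A morphism $e\to e'$ in the limit is locally given by $\gamma_n\in H_n$ such that $\gamma_{n+1}$ maps to $\nu_{e'}(c_n)\gamma_n$ for some $c_n\in K_{n+1}$. Write $c_n=\iota(b_{n+1})^{-1}b_n$ with $b_n\in K_{n+1}$. Then the elements $\nu_{e'}(b_n)\gamma_n$ are strictly compatible, and they are the only strictly compatible representatives. Since $\lim H_n=K$, the functor is fully faithful.
\end{proof}

\section{The sheared Grassmannian}
\label{Se:Gr}

\subsection{Definition}

Let $\CCC$ be the category of $p$-complete torsion-free rings. A homomorphism in $\CCC$ is a covering if it is one modulo every $p^m$. A sheaf on $p$-nilpotent rings is evaluated on $R\in\CCC$ by taking the limit over the rings $R/p^m$. The ring $\sW(R)$ is contained in $W(R)\times Q^{\perf}(R/p)$ and is therefore torsion-free.

We say that $R$ has \emph{perfect reduction} if $(R/p)_{\red}$ is perfect. Then $\sW(R)\to R$ is surjective with Henselian kernel $V\sW(R)$. If $R/p$ is of finite type over $\mathbb F_p$, adjoining all $p$-power roots of a set of generators gives a covering with perfect reduction.

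For a smooth affine group scheme $\GGG$ over $\ZZ_p$, let $\sGr_\GGG$ be the sheaf on $\CCC$ associated to
\[
R\mapsto\GGG(\sW(R)[1/p])/K(R).
\]
By descent, a section $y$ over $R$ gives a $K$-torsor $\EEE_y$ over $\Spf R$. Its sections over $R'\in\CCC$ are the representatives of $y_{R'}$.

\subsection{Detecting integrality}

Let $\Lambda$ be a representation of $\GGG$ on a finite free $\ZZ_p$-module, and let $z\in\Lambda[1/p]$. We call $y$ \emph{$z$-integral} if its local representatives $b$ satisfy $b^{-1}z\in\Lambda\otimes\sW$. A homomorphism $R\to R'$ in $\CCC$ is a \emph{test map} if $R/p\to R'/p$ is injective and $(R/p)_{\red}$ is seminormal.

\begin{Lemma}
\label{Le:test}
Let $R\to R'$ be a test map. A section $y\in\sGr_\GGG(R)$ is $z$-integral if $y_{R'}$ is. The map $\sGr_\GGG(R)\to\sGr_\GGG(R')$ is injective.
\end{Lemma}

\begin{proof}
Let $\NNN$ be the locally free $\sW$-module associated to $\EEE_y$ and $\Lambda$. It is the fiber product over $\NNN_Q$ of its base changes $\NNN_W$ and $\NNN_{Q^{\perf}}$. After Zariski localization, $\NNN_W$ is free. Choose $c$ such that $s=p^cz$ is a section of $\NNN$ over $R$. We must show that $s$ is divisible by $p^c$.

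We have $R[1/p]\cap R'=R$. Comparing Witt coordinates in $W(R'[1/p])$ gives $W(R)[1/p]\cap W(R')=W(R)$. So $s=p^cs_1$ in $\NNN_W$.

Let $R_1$ be a covering of $R$ that trivializes $\NNN$. By (W1), $Q^{\perf}(R_1)/p^c$ injects into $W_c((R_1)_{\perf})$. By flatness, the latter injects into $W_c((R_1\otimes_RR')_{\perf})$. So $s=p^cs_2$ in $\NNN_{Q^{\perf}}$.

The images of $s_1$ and $s_2$ in $\NNN_Q$ agree over $R'$. By (W3), $Q(R/p^m)=W(R/p^m)/\hat W(R/p^m)$, and this injects into $Q(R'/p^m)$. Hence $s_1$ and $s_2$ glue, which proves the first assertion.

For the second, choose a closed embedding $\GGG\subseteq\GL(\Lambda)$ and apply the first assertion to $\GGG\times\GGG$ acting on $\End(\Lambda)$, with $z$ the identity.
\end{proof}

Let $X$ be a quasi-compact separated flat formal scheme over the ring of integers of a finite extension of $\QQ_p$. We call $X$ \emph{good} if its special fiber is seminormal, in particular reduced, and has finitely many irreducible components. In what follows, $C$ ranges over complete algebraically closed non-archimedean extensions of the base field.

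\begin{Cor}
\label{Co:points}
Over a good formal scheme, a section of $\sGr_\GGG$ is determined by its values at all $\OOO_C$-points, and it is $z$-integral if all these values are.
\end{Cor}

\begin{proof}
Let $\Spf R$ be an affine open subset. The completed localization of $R$ at a generic point of the special fiber is a discrete valuation ring, which embeds into some $\OOO_C$. The resulting map from $R$ to a finite product of such rings $\OOO_C$ is a test map.
\end{proof}

\subsection{Reduction of the structure group}

\begin{Lemma}
\label{Le:reduction}
Let $\GGG\subseteq\GL(\Lambda)$ be a smooth closed subgroup with reductive generic fiber, and let $X$ be good and of finite type. A section $y\in\sGr_{\GL(\Lambda)}(X)$ lies in the subsheaf $\sGr_\GGG$ if this holds at all $\OOO_C$-points.
\end{Lemma}

\begin{proof}
By \cite[Proposition 1.3.2]{Ki}, $\GGG$ is the scheme-theoretic stabilizer of a vector in a representation of $\GL(\Lambda)$. Let $Z$ be the normalization of the closure of its orbit. By Zariski's main theorem, $Z^\circ=\GL(\Lambda)/\GGG$ is an open subscheme of the flat affine scheme $Z$. Embed $Z$ equivariantly as a closed subscheme of a representation, and let $z\in Z^\circ(\ZZ_p)$ be the base point.

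Let $b$ represent $y$ over a covering $R_1$ with perfect reduction. By Corollary \ref{Co:points} we have $b^{-1}z\in Z(\sW(R_1))$. The locus in $\Spec R_1/p$ that maps to $Z^\circ$ is the inverse image of an open subset of $X$. This subset contains every closed point, because closed points lift to $\OOO_C$-points. Since $\sW(R_1)\to R_1/p$ is surjective with Henselian kernel, it follows that $b^{-1}z\in Z^\circ(\sW(R_1))$.

The Henselian property also shows that, over an \'etale covering of $R_1$, we have $b^{-1}z=hz$ with $h\in\GL(\Lambda)(\sW)$. Then $bh$ is a representative of $y$ in $\GGG(\sW[1/p])$.
\end{proof}

\section{Descent along convolution morphisms}
\label{Se:descent}

Let $\OOO'$ be the ring of integers of a finite extension of $\QQ_p$, with uniformizer $\varpi$. Let $\pi:Y\to X$ be a proper morphism of flat $\OOO'$-schemes of finite type. We assume that its special fiber is a convolution morphism
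\[
Y_0=\Gr_{\mu_1}\tilde\times\cdots\tilde\times\Gr_{\mu_s}\longrightarrow X_0=\Gr_{\le\mu_1+\dots+\mu_s}.
\]
Here the $\mu_j$ are dominant minuscule cocharacters of a split reductive group with simply connected derived group, and $\Gr$ is its affine Grassmannian over the residue field.

\subsection{Vector bundles}

A vector bundle will be called \emph{flat on fibers} if its pullback to every smooth projective curve mapping to a geometric fiber is semistable of degree zero.

\begin{Lemma}
\label{Le:VB}
Let $X'$ be an affine Noetherian scheme that is flat over $X/\varpi^m$, and let $Y'=Y\times_XX'$. Then $H^0(Y',\OOO_{Y'})=H^0(X',\OOO_{X'})$ and $H^1(Y',\OOO_{Y'})=0$. Every vector bundle on $Y'$ that is flat on fibers descends to $X'$.
\end{Lemma}

\begin{proof}
Let $m=1$. The lengths of the translations by the dominant cocharacters $\mu_j$ add up. Concatenating reduced words for them gives a reduced word $s_1\cdots s_l\omega$, with $\omega$ of length zero, for the translation by their sum. The associated Demazure variety $D$ maps birationally to $Y_0$. The morphism $D\to X_0$ factors as $D=D_l\to\dots\to D_0=X_0$ with
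\[
D_i=P_{s_1}\times^I\cdots\times^IP_{s_i}\times^IS_{s_{i+1}\cdots s_l\omega}.
\]
Here $I$ is an Iwahori subgroup, the $P_s$ are the minimal parahoric subgroups, and $S_w\subseteq\Gr$ is an Iwahori Schubert variety. These Schubert varieties are normal \cite{Fa}. Thus each step $\psi:D_i\to D_{i-1}$ satisfies $\psi_*\OOO_{D_i}=\OOO_{D_{i-1}}$. Locally on its target, $D_i$ is a closed subscheme of a trivial $\PP^1$-bundle, so the higher direct images of $\OOO_{D_i}$ vanish. All this persists after base change to $X'$, and the cohomological assertions follow from the Leray spectral sequence for $D\to Y_0\to X_0$.

We claim that a bundle $\NNN$ that is flat on fibers descends along each $\psi$. Near a finite fiber, $\psi$ is an isomorphism. Any other scheme-theoretic fiber is a projective line, on which $\NNN$ is trivial. The graded pieces of the adic filtration along this fiber are globally generated sheaves on $\PP^1$, so they have no $H^1$. By the theorem on formal functions, the trivialization extends to a neighborhood of the fiber. This proves the claim.

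The descended bundle is again flat on the fibers over $X'$, since curves lift along $\psi$ after a finite covering. Thus the pullback to $D\times_XX'$ of the given bundle descends to $X'$. So does the bundle itself, because $D\to Y_0$ is birational with smooth target.

For general $m$, the cohomological assertions follow by d\'evissage. Locally on $X'$ the bundle is trivial modulo $\varpi$, and the trivialization lifts because $H^1$ vanishes.
\end{proof}

\subsection{Sheared lattices}

We denote $p$-adic completions of schemes by a hat.

\begin{Lemma}
\label{Le:H0}
Let $\Spf R\subseteq\hat X$ be affine, let $R_1$ be a covering of $R$ with perfect reduction, and let $Y_1=\hat Y\times_{\hat X}\Spf R_1$. Then $Q(R_1)=Q(Y_1)$ and $\sW(R_1)=\sW(Y_1)$.
\end{Lemma}

\begin{proof}
We may work modulo $\varpi^m$. Then $R_1$ is a filtered colimit of Noetherian rings $R'$ that are flat over $X/\varpi^m$. By Lemma \ref{Le:VB}, the sections of $W$ and of $\hat W$ over $R_1$ and over $Y_1$ agree. It therefore suffices to prove $H^1(Y_1,\hat W)=0$.

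By (W3), we must show that a line bundle on $Y_1\times\mathbb A^1$ that is trivial along $T=0$ is trivial. The bundle and the trivialization are defined over some $R'$. The bundle has degree zero on all curves in the fibers over $R'[T]$, so it descends to $R'[T]$ by Lemma \ref{Le:VB}. It becomes trivial over $R_1[T]$, because $(R_1)_{\red}$ is seminormal.
\end{proof}

Via $\sW\to W$, a section of $\sGr_\GGG$ over a formal scheme induces a morphism from the perfection of its special fiber to the Witt vector affine Grassmannian $\Gr^W_\GGG$.

\begin{Prop}
\label{Pr:descent}
Let $y\in\sGr_{\GL_t}(\hat Y)$. If the induced morphism $(Y_0)_{\perf}\to\Gr^W_{\GL_t}$ factors through $(X_0)_{\perf}$, then $y$ descends uniquely to $\hat X$.
\end{Prop}

\begin{proof}
Uniqueness follows from Lemma \ref{Le:H0}, so we may shrink $\hat X=\Spf R$. Let $\NNN$ be the locally free $\sW$-module defined by $y$.

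The vector bundle $\NNN/(V,\varpi)$ on $Y_0$ has a Frobenius pullback that descends to $X_0$. Hence it is flat on fibers, and by Lemma \ref{Le:VB} we may assume that it is trivial. The graded pieces of the $V$-filtration of $\NNN_W$ are vector bundles on $\hat Y$. Their reductions modulo $\varpi$ are Frobenius pullbacks of $\NNN/(V,\varpi)$, so they have no $H^1$. Thus a basis lifts, and $\NNN_W$ is free.

We may also assume that the Witt vector lattice over $(X_0)_{\perf}$ is given by a matrix $\bar b$. Choose $R_1$ as in Lemma \ref{Le:H0}. By (W1), we can approximate $\bar b$ and $\bar b^{-1}$ $p$-adically by matrices over $Q^{\perf}(R_1)[1/p]$. Since $p$ lies in the Jacobson radical of $Q^{\perf}(R_1)$, a close enough approximation $b_0$ of $\bar b$ is invertible and spans the same Witt vector lattice.

Let $b$ be a local representative of $y$ over $Y_1$. The matrices $b_0^{-1}b$ and $b^{-1}b_0$ are integral over the Witt vectors of the perfection. They are then integral over $Q^{\perf}$, because $Q^{\perf}/p^c$ injects into $W_c((-)_{\perf})$. Hence $\NNN_{Q^{\perf}}$ is free over $Y_1$.

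The two bases of $\NNN_Q$ obtained in this way differ by an element of $\GL_t(Q(Y_1))$. By Lemma \ref{Le:H0} and (W3), this element lifts to $\GL_t(W(R_1))$. So $\NNN$ is free over $Y_1$, and $y$ is represented there by a matrix over $\sW(Y_1)[1/p]=\sW(R_1)[1/p]$. Its class descends to $R$, by Lemma \ref{Le:H0} applied to $R_1\hat\otimes_RR_1$.
\end{proof}

\section{The local model}
\label{Se:local-model}

From now on, $(G,\GGG,\mu)$ is as in the introduction.

\subsection{Recollections}

For $C$ over $E$ we have $\Ainf=W(\OOO_C^\flat)=W^{\perf}(\OOO_C)$, with $\varphi=F$, and the projection to $\OOO_C$ is $\theta$; see \cite[\S3]{BMS}. A generator $\xi$ of $\ker\theta$ maps to $V(\epsilon)$ in $\sW(\OOO_C)$ for a unit $\epsilon$. Hence $\varphi(\xi)$ maps to $p\epsilon$. Let
\[
\LLL(C)=\GGG(\Ainf[1/\xi])\cap G(\BdR)\,\mu(\xi)\,G(\BdR).
\]
Let $P_\mu$ be the parabolic subgroup of those $x$ for which $\mu(t)^{-1}x\mu(t)$ has a limit as $t\to0$. For $g=h_1\mu(\xi)h_2\in\LLL(C)$ put $y(g)=\theta(h_1)P_\mu$.

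By Anschütz \cite{An}, every $\GGG$-torsor on the punctured spectrum of $\Ainf$ is trivial. Together with Beauville--Laszlo gluing, this shows that $y$ induces a bijection
\[
\LLL(C)/\GGG(\Ainf)\cong(G/P_\mu)(C).
\]

We use the following properties of the local model, with the sign convention that matches this bijection.

\begin{enumerate}
\item[(L1)] $M$ is a flat projective $\OOO$-model of the flag variety $G/P_\mu$ with an action of $\GGG$. It is functorial in $(\GGG,\mu)$. Up to extension of the reflex field, it depends only on the adjoint datum \cite{AGLR}.
\item[(L2)] The special fiber is Frobenius split, hence seminormal. See \cite{AGLR} for $p\ge5$ and \cite{GL,CL} in general. Thus $\hat M$ is good.
\item[(L3)] The perfection of the special fiber is the $\mu$-admissible locus in $\Gr^W_\GGG$. For $g\in\LLL(C)$, the point $y(g)\in M(\OOO_C)$ specializes to the class of the image of $g$ under $\Ainf\to W(\OOO_C/\Fm)$ \cite{AGLR}.
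\item[(L4)] If $\GGG$ is the Weil restriction of a split reductive group with simply connected derived group, then $M$ is the Beilinson--Drinfeld Schubert variety recalled in \S\ref{Se:splitting}, and its special fiber is the reduced Schubert variety \cite{Le,AGLR}.
\end{enumerate}

\begin{Prop}[Theorem \ref{Th:Sheared}]
\label{Pr:gamma}
There is a unique section $\gamma\in\sGr_\GGG(\hat M)$ whose value at $y(g)$ is represented by $\varphi(g)$ for all $C$ and all $g\in\LLL(C)$.
\end{Prop}

Uniqueness follows from Corollary \ref{Co:points}. Existence is proved in \S\S\ref{Se:splitting}--\ref{Se:general}.

We will use two elementary facts on a minuscule cocharacter $\lambda$ of a split reductive group $H$. Both are checked on the big cell. Consider the conjugation $x\mapsto\lambda(z)^{-1}x\lambda(z)$. First, it extends to a homomorphism
\begin{equation}
\label{Eq:minuscule}
H_{(zz')}\to H_{(z')}
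\end{equation}
over $\ZZ[z,z']$. Second, let $H^\lambda$ be the dilatation of $H$ over $\ZZ[z]$ with center $P_\lambda$ along $z=0$. It is a smooth affine group scheme with a projection $\rho:H^\lambda\to H$, and the conjugation extends to $\rho':H^\lambda\to H$. Thus
\begin{equation}
\label{Eq:rho}
\rho(x)\lambda(z)=\lambda(z)\rho'(x).
\end{equation}

\subsection{The splitting model}
\label{Se:splitting}

Let $L/\QQ_p$ be finite, let $H$ be split reductive with simply connected derived group, and let $\GGG'=\Res_{\OOO_L/\ZZ_p}H$. Let $\mu'$ be a minuscule class for $\GGG'$ that is defined over $E$, and let $M'$ be its local model, viewed over $\OOO$. Choose a finite extension of $E$, with ring of integers $\OOO'$, that receives all embeddings $\tau_1,\dots,\tau_s$ of $L$. Write $\mu'=(\mu_1,\dots,\mu_s)$ with $\mu_j$ dominant.

We have $\OOO_L=\ZZ_p[\alpha]$ with $\alpha=\zeta+\pi_L$, where $\zeta$ is a Teichm\"uller generator of the residue field and $\pi_L$ is a uniformizer. For an $\OOO'$-algebra $R$ put $z_j=u-\tau_j(\alpha)$ and $f=\prod z_j$. Let $S$ be the $f$-adic completion of $R[u]$, so that $S/f=R\otimes\OOO_L$.

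Let $Y_{s+1}=\Spec\OOO'$. Define recursively
\[
Y_j=H(S)\times^{H^{\mu_j}(S)}Y_{j+1},
\]
where $z=z_j$ and the contracted product is formed with $\rho$ and $\rho'$. This is a $Y_{j+1}$-bundle over $H/P_{\mu_j}$. We write its points as $[h_j,\dots,h_s]$. By \eqref{Eq:minuscule}, such a point depends only on the classes of the $h_i$ modulo $f$.

The splitting model is $Y=Y_1$. The rule
\[
[h_1,\dots,h_s]\mapsto h_1\mu_1(z_1)\cdots h_s\mu_s(z_s)\,H(S)
\]
defines a morphism to the Beilinson--Drinfeld Grassmannian, and (L4) says that its scheme-theoretic image is $M'_{\OOO'}$. The morphism $Y\to M'_{\OOO'}$ is an isomorphism on generic fibers. It satisfies the assumptions of \S\ref{Se:descent} for a product of copies of $H$.

\begin{Lemma}
\label{Le:splitting}
There is a section of $\sGr_{\GGG'}$ over $\hat Y$ with the values prescribed in Proposition \ref{Pr:gamma}.
\end{Lemma}

\begin{proof}
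Let $R\in\CCC$ be an $\OOO'$-algebra with perfect reduction. Put $A=\sW(R)\otimes\OOO_L$ and $I=V\sW(R)\otimes\OOO_L$, with $F$ and $V$ acting on the first factor. Then $A/I=S/f$, and the ideal $I$ is Henselian.

The Teichm\"uller elements $[\tau_j\zeta]$ and $[\tau_j\pi_L]$ lie in $\sW(\OOO')$. Put
\[
\xi_j=1\otimes\alpha-([\tau_j\zeta]+[\tau_j\pi_L])\otimes1\in A.
\]
This element lifts $z_j$, so $\prod\xi_j=V(\epsilon')$ for some $\epsilon'\in A$. Over the residue field of $\OOO'$, the product becomes $m(\alpha)^{e(L/\QQ_p)}$, where $m$ is the minimal polynomial of $\zeta$. This is $p$ times a unit. Hence $\epsilon'$ is a unit, and $\prod F(\xi_j)=p\epsilon'$.

For $h_j,\dots,h_s\in H(A)$ let
\[
b_j=F(h_j)\mu_j(F\xi_j)\cdots F(h_s)\mu_s(F\xi_s)\in H(A[1/p]).
\]
We claim that $b_jH(A)$ depends only on the point $[h_j,\dots,h_s]\in Y_j(R)$.

We argue by descending induction on $j$. Suppose that $h'_j,\dots,h'_s$ define the same point. By the definition of $Y_j$, and since $H^{\mu_j}(A)\to H^{\mu_j}(A/I)$ is surjective, there are $x\in H^{\mu_j}(A)$ and $h\in H(I)$ with
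\[
h'_j=h\,h_j\,\rho(x),\qquad[h_{j+1},\dots,h_s]=[\rho'(x)h'_{j+1},\dots,h'_s].
\]
By \eqref{Eq:rho} and the induction hypothesis, $b'_jH(A)=F(h)b_jH(A)$. Now $F(h)\in H(pA)$, and repeated use of \eqref{Eq:minuscule} gives $b_j^{-1}H(pA)b_j\subseteq H(A)$. This proves the claim. By descent, the classes of $b_1$ define a section over $\hat Y$.

Let $R=\OOO_C$. Replacing $[\tau_j\pi_L]$ by $[(\tau_j\pi_L)^\flat]$ lifts $\xi_j$ to an element $\tilde\xi_j\in\Ainf\otimes\OOO_L$, and $\prod\tilde\xi_j$ is $\xi$ times a unit. Choose the $h_j$ in $H(\Ainf\otimes\OOO_L)$ and put $g=h_1\mu_1(\tilde\xi_1)\cdots h_s\mu_s(\tilde\xi_s)$. Then $b_1$ is the image of $\varphi(g)$.

In $\BdR\otimes\OOO_L=\prod_j\BdR$, the element $\tilde\xi_j$ is a uniformizer in the $j$-th factor and a unit in the others. Thus $g\in\LLL(C)$. The $j$-th component of $y(g)$ is the class of $h_1\mu_1(z_1)\cdots\mu_{j-1}(z_{j-1})h_j$ evaluated at $u=\tau_j(\alpha)$. This is also the $j$-th component of the image of $[h_1,\dots,h_s]$ in $M'(C)$.
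\end{proof}

\subsection{Descent to the local model}

Fix a closed embedding $\GGG'\subseteq\GL(\Lambda)$.

\begin{Lemma}
\label{Le:Res}
There is a section of $\sGr_{\GL(\Lambda)}$ over $\hat M'$ with the values prescribed in Proposition \ref{Pr:gamma}.
\end{Lemma}

\begin{proof}
Closed points of $\hat Y$ lift to $\OOO_C$-points. By (L3), the section of Lemma \ref{Le:splitting} therefore satisfies the hypothesis of Proposition \ref{Pr:descent}. We obtain a section $\gamma'$ over $\hat M'_{\OOO'}$. It remains to descend $\gamma'$ from $\OOO'$ to $\OOO$.

The dominant cocharacter $\mu'$ is defined over $E$. It gives a base point $o\in M'(\OOO)$, whose orbit is dense in the special fiber. It also gives a reflex norm $N:\Res_{\OOO/\ZZ_p}\GG_m\to\GGG'$.

Let $\beta\in\sW(\OOO)\otimes\OOO$ be the element $\xi_1$ formed with $E$ in place of $L$ and with $\tau_1$ the identity. Write $\beta=1\otimes\alpha_E-a\otimes1$, and let $f_E$ be the minimal polynomial of $\alpha_E$. Then $\beta$ divides $f_E(a)$, which is the Verschiebung of a unit. So $F\beta$ is invertible after inverting $p$. The lift $\tilde\beta\in\Ainf\otimes\OOO$ satisfies $N(\tilde\beta)\in\LLL(C)$ and $y(N(\tilde\beta))=o$. Hence $N(F\beta)$ defines a section over $\OOO$ with the prescribed value at $o$.

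Let $\tilde K'=\GGG'(W^{\perf})$. This is a flat affine formal group scheme. Its special fiber is a limit of smooth geometrically connected schemes along faithfully flat morphisms, so $\tilde K'$ is good over any base. Consider the morphism $\tilde K'_\OOO\to\hat M'$ given by $h\mapsto ho$. On its source we have the section $F(h)N(F\beta)$. By Corollary \ref{Co:points}, this section agrees over $\OOO'$ with the pullback of $\gamma'$.

Let $B=\OOO'\otimes_\OOO\OOO'$. We have shown that the two pullbacks of $\gamma'$ to $\hat M'_B$ agree over $\tilde K'_B$. Since the special fiber of $M'$ is reduced and the orbit of $o$ is dense in it, $\tilde K'_B\to\hat M'_B$ is locally given by test maps. By Lemma \ref{Le:test} the two pullbacks agree, and $\gamma'$ descends.
\end{proof}

\subsection{General parahorics}
\label{Se:general}

\begin{proof}[Proof of Proposition \ref{Pr:gamma}]
Choose a $z$-extension $G_1\to G$. Its kernel is an induced torus, so $\mu$ lifts to a class $\mu_1$ defined over $E$. Let $G_2$ be the fiber product of $G_1$ and $\Res_{E/\QQ_p}\GG_m$ over $G_1^{\mathrm{ab}}$, formed with the reflex norm of $\mu_1$. Then $\mu_1$ lifts to a class $\mu_2$ with reflex field $E$. Let $\GGG_2\to\GGG$ be the corresponding morphism of parahorics. By (L1), both have local model $M$.

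The group $G_2$ has simply connected derived group and induced abelianization. So its parahorics are full stabilizers of points of the building, and over $\breve\QQ_p$ the centralizer of a maximal split torus is an extension of induced tori. Choose a rational point defining $\GGG_2$, and a finite extension $L$ over which this point becomes hyperspecial with split reductive model $H$.

For odd $p$ and under the above condition on tori, the morphism $G_2\to\Res_{L/\QQ_p}G_{2,L}$ extends to a closed immersion of stabilizer group schemes; see \cite[\S2.4]{KZ} and \cite[\S2.1]{KPZ}. Thus we have a closed immersion
\[
\GGG_2\subseteq\GGG'=\Res_{\OOO_L/\ZZ_p}H
\]
and, by (L1), a morphism $M\to M'$.

Pull back the section of Lemma \ref{Le:Res} to $\hat M$. Its value at every $\OOO_C$-point lies in $\sGr_{\GGG_2}$. By Lemma \ref{Le:reduction} it is a section of $\sGr_{\GGG_2}$, and its image in $\sGr_\GGG$ is the required $\gamma$.
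\end{proof}

\subsection{The modification datum}

\begin{Lemma}
\label{Le:Ad}
For $g\in\LLL(C)$, the conjugation $\Ad(g)^{-1}$ extends to a homomorphism $\GGG_{(\xi)}\to\GGG$ over $\Ainf$.
\end{Lemma}

\begin{proof}
It is defined over $\Ainf[1/\xi]$, and over $\BdR$ by \eqref{Eq:minuscule}. The intersection of these two rings is $\Ainf$, and $\GGG_{(\xi)}$ is flat.
\end{proof}

\begin{Prop}
\label{Pr:datum}
The torsor $\EEE=\EEE_\gamma$ underlies a unique modification datum such that, over rings in $\CCC$, we have $h\cdot b=F(h)b$ and $\Phi_b=\Ad(b)^{-1}$.
\end{Prop}

\begin{proof}
Let $\Lambda$ be a finite conjugation-stable submodule of the coordinate ring of $\GGG$ that generates it as an algebra. Let $\Lambda_1$ be the intersection of $\Lambda[1/p]$ with the coordinate ring of $\GGG_1$; it is a finite free module. Let $z:\Lambda\to\Lambda_1$ be the inclusion, and let $\GGG$ act on $\Hom(\Lambda,\Lambda_1)$ through $\Lambda$.

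The conjugation $\Ad(b)^{-1}$ extends to $\GGG_1\to\GGG$ if and only if $b^{-1}z$ is integral. At $\OOO_C$-points this holds by Lemma \ref{Le:Ad}, because $\varphi(\xi)$ maps to $p\epsilon$. By Corollary \ref{Co:points} it holds for all local representatives of $\gamma$. This defines $\Phi$ over a covering of $\hat M$, and then on all of $\EEE$ by equivariance and descent.

Let $\tilde K=\GGG(W^{\perf})$. The formal scheme $\tilde K\times\hat M$ is good, and on it the sections $\gamma(hx)$ and $F(h)\gamma(x)$ agree at $\OOO_C$-points. So they are equal, and $b\mapsto F(h)b$ defines an action of $\tilde K$ on $\EEE$. Relation \eqref{Eq:M1} for $h\in\tilde K$ can be checked over rings in $\CCC$ after inverting $p$, where it is evident.

The kernel of $\tilde K\to\GGG$ is also flat. If $h$ is a point of this kernel over a ring in $\CCC$, with image $V(c)$ in $K$, then
\[
F(h)b=\iota(c)b=b\,\Phi_b(c).
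\]
By flatness, $he=e\Phi_e(c)$ holds over all $p$-nilpotent rings. In particular, the kernel of $\tilde K\to K$ acts trivially. Since $\tilde K\to K$ is surjective by Lemma \ref{Le:surj}, we obtain an action of $K$ satisfying \eqref{Eq:M1} and \eqref{Eq:M2}.
\end{proof}

\section{Geometric conclusions}
\label{Se:conclusions}

We define $\sBT_n^{\GGG,\mu}$ and $\Disp_n^{\GGG,\mu}$ by the datum of Proposition \ref{Pr:datum}. Theorem \ref{Th:Gerbe} is then Proposition \ref{Pr:gerbe}, and the finite level part of Theorem \ref{Th:Main} is Proposition \ref{Pr:alg}. In view of Proposition \ref{Pr:limit}, it remains to describe the points of $\sBT_\infty=[\EEE/K]$.

\subsection{Perfect rings}

Let $\mathcal A$ be the inverse image of the admissible locus in the Witt vector loop group of $G$. The stack of shtukas bounded by $\mu$ is the quotient of $\mathcal A$ by the action $h*g=hg\varphi^{-1}(h)^{-1}$ of $\GGG(W)$.

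\begin{Prop}
\label{Pr:perfect}
On perfect $k$-algebras, $\sBT_\infty$ is the stack of shtukas bounded by $\mu$.
\end{Prop}

\begin{proof}
By (L3), $\gamma$ induces on the admissible locus the morphism $g\mapsto\varphi(g)$; this can be checked on closed points. Hence $g\mapsto\varphi(g)$ identifies $\mathcal A$ equivariantly with the restriction of $\EEE$ to perfect rings.

The perfection of a covering of a perfect ring is faithfully flat, and its \v Cech nerve consists of perfect rings. Since $K$ is an fpqc sheaf that equals $\GGG(W)$ on perfect rings, $K$-torsors over a perfect ring are the same as $\GGG(W)$-torsors.
\end{proof}

\subsection{Breuil--Kisin--Fargues modules}

The groupoid of Breuil--Kisin--Fargues modules with $\GGG$-structure of type $\mu$ is the quotient of $\LLL(C)$ by the action $h*g=hg\varphi^{-1}(h)^{-1}$ of $\GGG(\Ainf)$.

Let $v=[\varepsilon]-1$, where $\varepsilon$ is a compatible system of primitive $p$-power roots of unity, and take $\xi=v/\varphi^{-1}(v)$.

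Every covering of $\OOO_C/p^m$ has a section. Indeed, syntomic algebras lift locally to $\OOO_C$, a finitely presented faithfully flat $\OOO_C$-algebra has a section, and sections can be chosen successively. Thus exact sequences of sheaves remain exact on $\OOO_C/p^m$.

\begin{Lemma}
\label{Le:OC}
The homomorphism $\Ainf\to\sW(\OOO_C)$ is surjective with kernel $\Fk=v\,W(\Fm^\flat)$.
\end{Lemma}

\begin{proof}
By (W3), $\hat W(\OOO_C)$ is a direct summand of $1+T\Fm\langle T\rangle$. Elements of $1+p^2T\OOO_C\langle T\rangle$ are $p$-th powers in this group. Hence the kernel of $\sW(\OOO_C)\to\sW(\OOO_C/p^2)$ lies in $p\,\sW(\OOO_C)$. As $F$ is surjective on $\sW(\OOO_C/p^2)$ and $p=FV$, it is surjective on $\sW(\OOO_C)$.

The kernel of $F$ consists of the elements of $\hat W(\OOO_C)$ with ghost components $(a,0,0,\dots)$. They correspond to the series $\exp(aT)$ in $1+T\Fm\langle T\rangle$, that is, to $a\in(\zeta_p-1)\Fm$. Therefore $F$ induces an isomorphism
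\[
\OOO_C/(\zeta_p-1)\Fm\cong\sW(\OOO_C)/p.
\]
Under this isomorphism the map from $\Ainf/p$ is $\theta\varphi^{-1}$. It is surjective with kernel $v\Fm^\flat$. By derived $p$-completeness, $\Ainf\to\sW(\OOO_C)$ is surjective.

Its kernel is contained in the kernel of $\Ainf\to W(\OOO_C)$, which is $v\Ainf$ by \cite[Lemma 3.23]{BMS}. Write it as $vJ$. The ring $\Ainf/J$ is torsion-free and $p$-complete, and its reduction modulo $p$ is $\OOO_C^\flat/\Fm^\flat$. Hence $J=W(\Fm^\flat)$.
\end{proof}

\begin{Prop}
\label{Pr:BKF}
The map $g\mapsto(y(g),\varphi(g))$ induces an equivalence
\[
[\LLL(C)/\GGG(\Ainf)]\cong\sBT_\infty(\OOO_C).
\]
\end{Prop}

\begin{proof}
All coverings of $\OOO_C/p^m$ split, and the groups $K(\OOO_C/p^m)$ have surjective transition maps. Hence $\sBT_\infty(\OOO_C)=[\EEE(\OOO_C)/K(\OOO_C)]$.

By Lemma \ref{Le:OC}, $\GGG(\Ainf)\to K(\OOO_C)$ is surjective with kernel $\GGG(\Fk)$. The map $\LLL(C)\to\EEE(\OOO_C)$ is equivariant and surjective, and its fiber through $g$ is $g\,\varphi^{-1}(\GGG(\Fk))$. For $h\in\GGG(\Fk)$ we have
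\[
\varphi(h*g)=\varphi(g)\,\sigma(h)h^{-1},\qquad\sigma(h)=\varphi(g^{-1}hg).
\]
So it suffices to show that $h\mapsto\sigma(h)h^{-1}$ is a bijection of $\GGG(\Fk)$.

Let $\mathfrak a\subseteq W(\Fm^\flat)$ be a finitely generated ideal. Since $\varphi(v/\xi)=v$, Lemma \ref{Le:Ad} shows that $\sigma$ maps $\GGG(v\mathfrak a)$ into $\GGG(v\varphi(\mathfrak a))$. The ideals $\varphi^i(\mathfrak a)$ tend to zero in the $(p,\xi)$-adic topology, so $\sigma^i(h)\to1$ for every $h\in\GGG(\Fk)$. Moreover $\Fk$ is closed. Hence $\sigma(h)h^{-1}=h'$ has the unique solution
\[
h=h'^{-1}\sigma(h'^{-1})\sigma^2(h'^{-1})\cdots.\qedhere
\]
\end{proof}

\subsection{Deformation rings}

Let $\kappa=\bar k$, and let $e\in\EEE(\kappa)$ lie over $x\in M(\kappa)$. By Proposition \ref{Pr:perfect}, $e=\varphi(g)$ for some $g\in G(W(\kappa)[1/p])$. In this subsection, Lie algebras are taken over $W(\kappa)$.

Let $\HHH$ be the connected Bruhat--Tits group scheme attached to the union of the facets of $\GGG$ and $g\GGG g^{-1}$. It maps to $\GGG$ both by the inclusion and by $\Ad(g)^{-1}$. The root space decomposition for an apartment containing both facets shows that
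\[
\Fh=\Lie\HHH=\Fg\cap\Ad(g)\Fg,
\]
and that the orbit of $x$ has dimension equal to the length of $\Fg/\Fh$. The special fiber of $\HHH$ is reduced and fixes $x$, so the orbit map induces a map $\Fg/\Fh\to T_xM$.

\begin{Lemma}
\label{Le:tangent}
The map $\Fg/\Fh\to T_xM$ is injective.
\end{Lemma}

\begin{proof}
We use the groups $\GGG\leftarrow\GGG_2\subseteq\GGG'$ of \S\ref{Se:general}, with the analogous notation for each, and choose $g$ in the image of $G_2$. For $\GGG'$ the assertion follows by comparing dimensions, since orbit maps in the affine Grassmannian of a split group are separable. As $\GGG_2\subseteq\GGG'$ is closed, $\Fg_2/\Fh_2$ injects into $\Fg'/\Fh'$, and this gives the assertion for $\GGG_2$. Finally, $\Fg_2/\Fh_2\to\Fg/\Fh$ is bijective, because both sides are sums over the same root spaces.
\end{proof}

\begin{Prop}
\label{Pr:def}
The point $e$ of $\sBT_\infty$ has no infinitesimal automorphisms. Its deformation functor is pro-represented by the complete local ring $R_x$ of $M\otimes\breve\OOO$ at $x$.
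\end{Prop}

\begin{proof}
For a $\kappa$-algebra $R$ and $h\in\HHH(\sW(R))$ we have
\begin{equation}
\label{Eq:stab}
h\,e=e\,F(\Ad(g)^{-1}h).
\end{equation}
Indeed, by Lemma \ref{Le:surj} we may take $h\in\HHH(W^{\perf})$. This functor is a perfect scheme, and over perfect rings \eqref{Eq:stab} is clear.

Let $N=\kappa\delta$ be the maximal ideal of the ring of dual numbers. An infinitesimal automorphism of $e$ is an element $h=[X]+Vc$ of $\Fg\otimes\hat W(N)$ with $he=eh$. Then $X$ fixes $x$, so $X$ comes from $\Fh$ by Lemma \ref{Le:tangent}. Since $F$ kills $\hat W(N)$, \eqref{Eq:stab} gives $[X]e=e$. By \eqref{Eq:M2}, the equation $he=eh$ becomes $[X]+Vc-\phi_ec=0$. So $h=0$ by Lemma \ref{Le:Zink}.

Let $\hat\EEE$, $\hat K$, and $\hat K_1$ denote the completions at $e$ and at the unit, viewed as functors on local Artin $\breve\OOO$-algebras with residue field $\kappa$. Torsors under $\hat K$ are trivial, because $\hat K$ is a successive extension of quasi-coherent sheaves on each such algebra. So the deformation groupoid is $\Def=[\hat\EEE/\hat K]$. By (W2), the functors $\hat\EEE$ and $\hat K$ preserve fiber products along surjections, and $\hat K$ preserves surjections. Together with the preceding paragraph, this shows that $\Def$ takes values in sets and preserves such fiber products.

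Let $\Def^\square=\hat\EEE/V(\hat K_1)$. It is a torsor over $\Def$ under the formal group of $\GGG$, which has dimension $r$. It is also formally smooth over $\Spf R_x$, with relative tangent space
\[
(\Fg\otimes\hat W(N))/(V-\phi_e).
\]
By Lemma \ref{Le:Zink} this space has dimension $r$. By Schlessinger's criterion, $\Def$ and $\Def^\square$ are therefore pro-represented by Noetherian rings $R_e$ and $R^\square$, and $R^\square$ is a power series ring in $r$ variables over both $R_e$ and $R_x$. Choose $t_1,\dots,t_r$ in the maximal ideal of $R^\square$ that restrict to coordinates on both closed fibers. Then $R_e\cong R^\square/(t_1,\dots,t_r)\cong R_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Main}]
Combine Propositions \ref{Pr:alg}, \ref{Pr:limit}, \ref{Pr:perfect}, \ref{Pr:BKF}, and \ref{Pr:def}.
\end{proof}

\begin{Remark}
\label{Re:reductive}
If $\GGG$ is reductive, then $M=\GGG/P_\mu$, and Corollary \ref{Co:points} shows that the value of $\gamma$ at $hP_\mu$ is represented by $F(h\mu(p))$. Hence $\sBT_\infty$ is the quotient of $K$ by the twisted conjugation action of the inverse image of $P_\mu$ in $K$. Up to conventions, this is the stack of $(\GGG,\mu)$-displays of \cite{La1} for the frame of sheared Witt vectors.
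\end{Remark}

\begin{thebibliography}{AGLR}

\bibitem[An]{An} J.~Ansch\"utz, \emph{Extending torsors on the punctured $\Spec(A_{\mathrm{inf}})$}, J. Reine Angew. Math. 783 (2022).

\bibitem[AGLR]{AGLR} J.~Ansch\"utz, I.~Gleason, J.~Louren\c co, T.~Richarz, \emph{On the $p$-adic theory of local models}, arXiv:2201.01234.

\bibitem[BMV]{BMV} B.~Bhatt, A.~Mathew, V.~Vologodsky, \emph{Sheared Witt vectors}, arXiv:2607.01178.

\bibitem[BMS]{BMS} B.~Bhatt, M.~Morrow, P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 128 (2018).

\bibitem[BS]{BS} B.~Bhatt, P.~Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).

\bibitem[CL]{CL} R.~Cass, J.~Louren\c co, \emph{Mod $p$ sheaves on Witt flags}, preprint (2025).

\bibitem[Dr1]{Dr1} V.~Drinfeld, \emph{On the Lau group scheme}, arXiv:2307.06194.

\bibitem[Dr2]{Dr2} V.~Drinfeld, \emph{Ring stacks conjecturally related to the stacks $\BT_n^{G,\mu}$}, arXiv:2510.04958.

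\bibitem[Fa]{Fa} G.~Faltings, \emph{Algebraic loop groups and moduli spaces of bundles}, J. Eur. Math. Soc. 5 (2003).

\bibitem[GM]{GM} Z.~Gardner, K.~Madapusi, \emph{An algebraicity conjecture of Drinfeld and the moduli of $p$-divisible groups}, arXiv:2412.10226.

\bibitem[GL]{GL} I.~Gleason, J.~Louren\c co, \emph{Tubular neighborhoods of local models}, Duke Math. J. 173 (2024).

\bibitem[Ho]{Ho} M.~Hoff, \emph{On parahoric $(\GGG,\mu)$-displays}, preprint (2023).

\bibitem[HL]{HL} M.~Hoff, E.~Lau, \emph{Sheared displays and $p$-divisible groups}, arXiv:2601.12565.

\bibitem[Ki]{Ki} M.~Kisin, \emph{Integral models for Shimura varieties of abelian type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[KP]{KP} M.~Kisin, G.~Pappas, \emph{Integral models of Shimura varieties with parahoric level structure}, Publ. Math. IH\'ES 128 (2018).

\bibitem[KPZ]{KPZ} M.~Kisin, G.~Pappas, R.~Zhou, \emph{Integral models of Shimura varieties with parahoric level structure, II}, preprint (2024).

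\bibitem[KZ]{KZ} M.~Kisin, R.~Zhou, \emph{Independence of $\ell$ for Frobenius conjugacy classes attached to abelian varieties}, arXiv:2103.09945.

\bibitem[La1]{La1} E.~Lau, \emph{Higher frames and $G$-displays}, Algebra Number Theory 15 (2021).

\bibitem[La2]{La2} E.~Lau, \emph{The Shimurian BT stack is a gerbe over truncated displays}, preprint (2025).

\bibitem[Le]{Le} B.~Levin, \emph{Local models for Weil-restricted groups}, Compos. Math. 152 (2016).

\bibitem[Pa]{Pa} G.~Pappas, \emph{On integral models of Shimura varieties}, Math. Ann. 385 (2023).

\bibitem[PR]{PR} G.~Pappas, M.~Rapoport, \emph{Local models in the ramified case, II. Splitting models}, Duke Math. J. 127 (2005).

\bibitem[SW]{SW} P.~Scholze, J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. 207 (2020).

\bibitem[XZ]{XZ} L.~Xiao, X.~Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.

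\bibitem[Zi]{Zi} T.~Zink, \emph{The display of a formal $p$-divisible group}, Ast\'erisque 278 (2002).

\end{thebibliography}

\end{document}
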